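\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator*{\Ave}{Ave}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Large coefficients in non-commutative $L_p$-spaces]{Large coefficients in non-commutative $L_p$-spaces for $0<p<1$ with applications to the isomorphic classification of the spaces $L_p(\cM)$ over $\mathrm{II}_1$ factors}
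\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $0<p<1$ the linear topological structure of $L_p(\cM)$ retains much of the algebraic structure of the $\mathrm{II}_1$ factor $\cM$. The space $L_p(\cM)$ is isomorphic to a complemented subspace of $L_p(\cR)$, where $\cR$ is the hyperfinite factor, only if $\cM\cong\cR$. If $\cM$ is a McDuff factor, there is a nonzero operator from $L_p(\cM)$ into $L_p(\cN)$ if and only if $\cM$ or its opposite is isomorphic to a subfactor of $\cN$. It follows that the $L_p$-spaces of the free group factors are not isomorphic to $L_p(\cR)$, and that separable $\mathrm{II}_1$ factors give rise to a continuum of pairwise non-isomorphic $L_p$-spaces, none of which is universal. This settles, in the range $0<p<1$, two basic questions on the classification of non-commutative $L_p$-spaces.
\end{abstract}
\maketitle

\section{Introduction}\noindent
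The isomorphic classification of Lebesgue spaces is as old as Banach space theory. In the separable case it has a short answer, since all atomless measures give the same space $L_p[0,1]$. When the measure is replaced with a trace on a von Neumann algebra, the natural counterparts of the unit interval are the $\mathrm{II}_1$ factors, and of these there is a great variety. One would like to know how much of a factor $\cM$ can be read from the space $L_p(\cM)$.

Isometries of non-commutative $L_p$-spaces come from Jordan homomorphisms \cite{Yeadon}, but isomorphisms are far less rigid. Haagerup, Rosenthal and Sukochev \cite{HRS} classified the spaces of hyperfinite semifinite algebras for $1\le p<\infty$, $p\neq2$, and found thirteen infinite-dimensional types. They also proved that all the free group factors $L(\FF_n)$ have isomorphic $L_p$-spaces. For $p=\infty$, Pisier \cite{Pisier} showed that $L(\FF_n)$ is isomorphic as a Banach space to $B(\ell_2)$, just as the hyperfinite factor $\cR$ is. Outside the hyperfinite class the classification problem is open (see \cite{HRS,PX} for background). Its first two instances are the following.
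\begin{enumerate}[label=(Q\arabic*), leftmargin=*]
\item Can $L_p(\cM)$ be isomorphic to $L_p(\cR)$ for a non-hyperfinite $\mathrm{II}_1$ factor $\cM$, for instance for $\cM=L(\FF_n)$?
\item How many isomorphism types of spaces $L_p(\cM)$ do the separable $\mathrm{II}_1$ factors produce?
\end{enumerate}

In the non-locally convex range, Sukochev and Xu \cite{SX} proved that the $L_p$-space of an infinite algebra does not embed into that of a finite one, and Pisier and Ricard \cite{PR} established the non-commutative Khintchine inequalities and Maurey factorization. Operators on the Schatten classes have been studied recently in \cite{HSY}. To our knowledge, no earlier result tells apart the $L_p$-spaces of two $\mathrm{II}_1$ factors when $p<1$.

There is a reason to expect this range to be the most rigid one. When $p<1$, a sum whose terms are controlled in $\ell_p$ can be large only if a few of its terms are large. This is the large coefficient technique of Kalton \cite{Kalton77}, which is also behind his description of the operators on $L_p[0,1]$ \cite{Kalton78,Kalton80}. Albiac, Ansorena and Bello \cite{AAB} used it to compare an arbitrary quasi-greedy basis of a Hardy space with the canonical one. They attach to each vector the places where it has a large coefficient, make these places distinct by means of the marriage lemma, and obtain lower estimates by averaging over signs. Here a similar principle appears in a problem in which no basis is available.

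We answer both questions for $0<p<1$. As for (Q1), if $L_p(\cM)$ is isomorphic to a complemented subspace of $L_p(\cR)$ then $\cM\cong\cR$ (Theorem~\ref{thm:hyperfinite}). As for (Q2), there is a continuum of types (Corollary~\ref{cor:continuum}). The latter comes from a stronger fact: if $\cM$ is a McDuff factor, the mere existence of a nonzero operator from $L_p(\cM)$ into $L_p(\cN)$ forces $\cM$ or its opposite to be a subfactor of $\cN$ (Theorem~\ref{thm:McDuff}). No complete boundedness or positivity is assumed. Our arguments say nothing about $p\ge1$.

Several ingredients have ancestors elsewhere. Lemma~\ref{lem:large} is a relative of Dor's disjointification lemma \cite{Dor}, and Lemma~\ref{lem:exact} follows Yeadon \cite{Yeadon}. Lemmas~\ref{lem:Nikishin} and~\ref{lem:UI} are weak forms of the factorization theorem of \cite{PR}, for which we give short direct proofs. Proposition~\ref{prop:matrix} is an analytic version of the decomposition of low-rank polynomial matrices in \cite{EGOW}.

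Section~\ref{sect:background} fixes the notation and states the results we quote. The tools are developed in Section~\ref{sect:tools}, and the main theorems are proved in Section~\ref{sect:main}. Section~\ref{sect:further} contains some additional consequences.

\section{Terminology and background}\label{sect:background}\noindent
Scalars are complex, and operators are linear and bounded. We fix $0<p<1$. The letter $C$ stands for constants that depend only on $p$, and $d\zeta$ is the normalized measure on the circle $\TT$.

\subsection{Factors}
All $\mathrm{II}_1$ factors have separable predual and carry their tracial state $\tau$. We write $\cM^{\op}$ for the opposite of $\cM$ and $\cM^t$, $t>0$, for its amplifications. A unital $*$-homomorphism between $\mathrm{II}_1$ factors preserves the trace, so it is an isomorphism onto a subfactor. We say that $\cM$ is \emph{McDuff} if $\cM\cong\cM\vt\cR$. In that case $\cM^t\cong\cM$ for all $t>0$, because $\cR^t\cong\cR$.

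\begin{theorem}[\cite{Connes}, \cite{Haagerup}]\label{thm:Connes}
Let $\cM$ be a non-hyperfinite $\mathrm{II}_1$ factor and $\theta>0$. There are unitaries $u_1,\dots,u_k\in\cM$ such that, for all $n$ and all $z_\nu\in\MM_n$,
\[
\Big\lVert\sum_{\nu=1}^k z_\nu\otimes u_\nu\Big\rVert\le\theta k\max_\nu\norm{z_\nu}.
\]
\end{theorem}

\begin{proof}
By Connes' theorem \cite{Connes} (see \cite[\S2]{Haagerup}), some family of $k$ unitaries has $\norm{\sum u_\nu\otimes\overline{u_\nu}}_{\min}<k$. Passing to all the words of a given length, we can assume that this norm is at most $\theta^2k$. Now apply Haagerup's inequality $\norm{\sum z_\nu\otimes u_\nu}^2\le\norm{\sum z_\nu\otimes\overline{z_\nu}}\,\norm{\sum u_\nu\otimes\overline{u_\nu}}_{\min}$.
\end{proof}

\begin{theorem}[\cite{Stormer}]\label{thm:Stormer}
Let $J$ be a Jordan $*$-homomorphism from a $C^*$-algebra into a von Neumann algebra. There is a central projection $c$ in the von Neumann algebra generated by the range of $J$ such that $cJ$ is a $*$-homomorphism and $(1-c)J$ is a $*$-antihomomorphism.
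\end{theorem}

\begin{theorem}[\cite{NPS}]\label{thm:NPS}
There are $\mathrm{II}_1$ factors $\cM_\alpha$, $\alpha\in\TT$, namely twisted group algebras of $\ZZ^2\rtimes SL_2(\ZZ)$, such that any given $\mathrm{II}_1$ factor contains a copy of $\cM_\alpha$ for at most countably many $\alpha$.
\end{theorem}

\subsection{Non-commutative $L_p$-spaces}
Let $\cA$ be a von Neumann algebra with a faithful normal semifinite trace $\tau$. The space $L_p(\cA)$ consists of the $\tau$-measurable operators $a$ with $\norm{a}_p^p=\tau(\abs{a}^p)<\infty$. We refer to \cite{FK,PX} for H\"older's inequality and the facts that follow. We have $\norm{a+b}_p^p\le\norm{a}_p^p+\norm{b}_p^p$. Equality holds if $a$ and $b$ are \emph{disjoint}, that is, if both their left supports and their right supports are orthogonal. The distribution function $d_s(a)=\tau(1_{(s,\infty)}(\abs{a}))$ satisfies
\[
d_{s+t}(a+b)\le d_s(a)+d_t(b),\qquad d_{st}(ab)\le d_s(a)+d_t(b).
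\]

Writing $\abs{a_k}=\abs{a_k}^{1-p/2}\abs{a_k}^{p/2}$ and using H\"older's inequality twice we get, for $a_k\in L_p(\cA)$ and $c_k\in\cA$,
\begin{equation}\label{eq:H}
\sum_k\norm{a_kc_k}_p^p\le\Big(\sum_k\norm{a_k}_p^p\Big)^{1-p/2}\Big(\sum_k\tau(\abs{a_k}^pc_kc_k^*)\Big)^{p/2}.
\end{equation}
In particular, if $c_1,\dots,c_m$ are projections with $\sum_kc_k\le2$, then
\begin{equation}\label{eq:spread}
\Ave_k\norm{ac_k}_p^p\le(2/m)^{p/2}\norm{a}_p^p.
\end{equation}
Taking adjoints gives the left-handed versions of both inequalities.

\subsection{The Fuglede--Kadison determinant}
Let $\cM$ be a finite factor. The determinant $\Delta(G)=\exp\tau(\log\abs{G})$ is multiplicative on invertible elements and satisfies $\Delta(e^X)=\abs{e^{\tau(X)}}$ (see \cite{FuKa}). Put
\[
\Phi(a)=\tau(\log(1+a^*a))=\tau(\log(1+aa^*)).
\]
Then $0\le\Phi(a)\le C\norm{a}_p^p$, the function $\Phi$ is continuous on $L_p(\cM)$, and multiplying $a$ by contractions does not increase $\Phi(a)$.

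\begin{lemma}\label{lem:Phi}
Given $A,Y\in\cM$, put $\ell=(1+AA^*)^{-1/2}$, $r=(1+A^*A)^{-1/2}$ and $Z=\ell Yr$.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item $\tau(1-\ell)=\tau(1-r)\le\Phi(A)$.
\item If $G=1+A^*Z$ is invertible, then
\[
\Phi(A+Y)=\Phi(A)+2\log\Delta(G)+\Phi(ZG^{-1}).
\]
\item $\int_\TT\Phi(A+t\zeta Y)\,d\zeta=\Phi(A)+t^2\norm{Z}_2^2+O(t^3)$ as $t\to0$.
\item $\Phi(A)\le\int_\TT\Phi(A+\zeta Y)\,d\zeta$. This holds also for $A,Y\in L_p(\cM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $1-e^{-t}\le t$. Since $A^*\ell=rA^*$, expanding gives
\[
r(1+\abs{A+Y}^2)r=G^*G+Z^*Z=G^*(1+\abs{ZG^{-1}}^2)G,
\]
and (ii) follows by taking determinants. For small $t$ the function $\log\Delta(1+t\zeta A^*Z)=\operatorname{Re}\tau(\log(1+t\zeta A^*Z))$ has mean zero on $\TT$. This yields (iii), and also the sub-mean value inequality on small circles. Hence $\Phi$ is subharmonic on complex lines, and (iv) follows by density.
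\end{proof}

\section{Large coefficients and their effect on the operators defined on $L_p(\cM)$}\label{sect:tools}\noindent
If the $p$-triangle inequality is almost an equality for a sum of functions, then at most points a single term dominates. Assigning each point to its dominant term produces disjoint sets, which play the role of the one-to-one maps given by the marriage lemma in \cite{AAB}. For operators, disjoint sets are replaced with a partition of unity.

\begin{lemma}\label{lem:large}
Let $\delta\ge0$, and let $a_1,\dots,a_m\in L_p(\cA)$ satisfy $\sum_k\norm{a_k}_p^p\le1$ and $\norm{\sum_ka_k}_p^p\ge1-\delta$. There are positive elements $P_k,Q_k\in\cA$ with $\sum_kP_k=\sum_kQ_k=1$ such that
\[
\sum_k\tau(\abs{a_k^*}^p(1-P_k))\le C\delta,\qquad\sum_k\tau(\abs{a_k}^p(1-Q_k))\le C\delta.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to find the $Q_k$, and we may assume that $\delta<1$. Let $a_k=w_kb_k$ be the polar decomposition, $h=\sum_kb_k$, and $h'=\sum_k\abs{a_k^*}$. The sum $\sum_ka_k$ is the product of the row $(w_kb_k^{1/2})_k$ and the column $(b_k^{1/2})_k$. By H\"older's inequality, $1-\delta\le\tau(h'^p)^{1/2}\tau(h^p)^{1/2}$. Since $\tau(h'^p)\le1$, we get $\tau(h^p)\ge1-2\delta$.

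Write $b_k^{1/2}=V_kh^{1/2}$, where $V_k\in\cA$ is a contraction vanishing on the kernel of $h$. Then $\sum_kV_k^*V_k$ is the support of $h$. Let $\nu_k$ be the measure on $(0,\infty)^2$ given by $\nu_k(I\times J)=\tau(1_I(b_k)1_J(h))$, and consider the convex function
\[
g_k(\theta)=\int s^{p}(s/t)^{\theta}\,d\nu_k(s,t),\quad0\le\theta\le1.
\]
Cutting with the projections $1_{(\varepsilon,\infty)}(h)$ and letting $\varepsilon\to0$, we obtain
\begin{align*}
g_k(0)&=\tau(b_k^p), & g_k(1)&=\norm{b_k^{p/2}V_k}_2^2\le g_k(0),\\
g_k(1/2)&=\tau(b_k^pV_k), & g_k(1-p)&=\norm{V_kh^{p/2}}_2^2.
\end{align*}
So $G_k=g_k(0)-g_k$ is concave and nonnegative, and
\[
\sum_kG_k(1-p)=\sum_k\tau(b_k^p)-\tau(h^p)\le2\delta.
\]
Using $1-V_k^*V_k\le2-V_k-V_k^*$ and concavity,
\[
\tau(b_k^p(1-V_k^*V_k))\le2G_k(1/2)\le\frac{G_k(1-p)}{\min\{p,1-p\}}.
\]
Take $Q_k=V_k^*V_k$, and add to $Q_1$ the projection onto the kernel of $h$.
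\end{proof}

We treat separately two kinds of operators: those that almost attain their norm at the identity, and those defined on a matrix algebra.

\subsection{Operators that almost attain their norm}
Let $\cP$ be a $\mathrm{II}_1$ factor.

\begin{definition}
An operator $\varphi\colon L_p(\cP)\to L_p(\cA)$ is \emph{$\delta$-extremal} if $\norm{\varphi}\le1$ and $\norm{\varphi(1)}_p^p\ge1-\delta$. The distance between two operators will be
\[
\rho(\varphi,\psi)=\sup\{\norm{\varphi(z)-\psi(z)}_p^p\colon z\in\cP,\ \norm{z}\le1\}.
\]
\end{definition}

\begin{lemma}\label{lem:exact}
Let $\cN$ be a $\mathrm{II}_1$ factor and $\cA=\cN\vt B(\ell_2)$. If there is a $0$-extremal operator $\varphi\colon L_p(\cP)\to L_p(\cA)$, then $\cP$ or $\cP^{\op}$ is isomorphic to a subfactor of $\cN^t$ for some $t>0$.
\end{lemma}

\begin{proof}
Let $(e_k)$ be a finite partition of unity into projections, and apply Lemma~\ref{lem:large} with $\delta=0$ to $a_k=\varphi(e_k)$. The right support $r_k$ of $a_k$ satisfies $r_k\le Q_k$, so these supports are mutually orthogonal. The same goes for the left supports. Hence, if $A=\varphi(1)=w\abs{A}$, then $a_k=Ar_k$ and $r_k$ commutes with $\abs{A}$.

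Choose $\varepsilon>0$ so that the finite projection $f=1_{[\varepsilon,1/\varepsilon]}(\abs{A})$ is not zero, and put $J(z)=\abs{A}^{-1}fw^*\varphi(z)$. Then $J(e_k)=fr_k$. Thus $J(1)=f$, and $J$ maps orthogonal projections to orthogonal projections of $f\cA f$. Let $h\in\cP$ be self-adjoint and let $(h_j)$ be step functions of $h$ converging to $h$ in norm. The sequence $(J(h_j))$ is Cauchy in the norm of $f\cA f$, converges to $J(h)$ in $L_p$, and satisfies $J(h_j^2)=J(h_j)^2$. It follows that $J\colon\cP\to f\cA f$ is a unital Jordan $*$-homomorphism. One of the two summands provided by Theorem~\ref{thm:Stormer} is nonzero, and it gives the embedding.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\varphi$ be $\delta$-extremal with $\delta>0$, and let $A=\varphi(1)$. Write $a\approx b$ if $\norm{a-b}_p^p\le C\delta^{p/2}$.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item For every contraction $z\in\cP$ there are $L_z,R_z\in\cA$ of norm at most $2$ such that $\varphi(z)\approx L_zA\approx AR_z$.
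\item For every self-adjoint unitary $s\in\cP$ there are contractions $L_s,R_s\in\cA$ such that $\varphi(szs)\approx L_s\varphi(z)R_s$ for all contractions $z\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\delta\le1$. We claim that for every self-adjoint contraction $h$ there are self-adjoint contractions $L_h$ and $R_h$ with
\begin{equation}\label{eq:LR}
\varphi(h^{i+j})\approx L_h^iAR_h^j,\quad i,j\ge0,\ i+j\le2.
\end{equation}
After a perturbation of norm at most $\delta$, we can suppose that $h=\sum_kc_ke_k$ has finite spectrum. Apply Lemma~\ref{lem:large} to $a_k=\varphi(e_k)$, and put $L_h=\sum_kc_kP_k$ and $R_h=\sum_kc_kQ_k$. Since $-2(1-Q_k)\le R_h-c_k\le 2(1-Q_k)$ and, by Kadison's inequality, $(R_h-c_k)^2\le\sum_l(c_l-c_k)^2Q_l\le4(1-Q_k)$, inequality \eqref{eq:H} gives
\[
\sum_k\norm{a_k(R_h-c_k)}_p^p\le C\delta^{p/2}.
\]
The same estimate holds for $(L_h-c_k)a_k$. As $A=\sum_ka_k$, the claim follows. Taking real and imaginary parts gives (i).

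Let $h$ and $k$ be self-adjoint contractions and $g=(h+k)/2$. By linearity, $2L_gA\approx(L_h+L_k)A$ and $2AR_g\approx A(R_h+R_k)$. Hence
\[
\varphi((h+k)^2)\approx4L_gAR_g\approx(L_h+L_k)A(R_h+R_k).
\]
Subtracting $\varphi(h^2)$ and $\varphi(k^2)$ we obtain
\[
\varphi(hk+kh)\approx L_hAR_k+L_kAR_h\approx L_h\varphi(k)+\varphi(k)R_h.
\]
By linearity, the relation between the two ends holds with any contraction $z$ in place of $k$. Applying it twice with $h=s$,
\[
2\varphi(z)+2\varphi(szs)\approx L_s^2\varphi(z)+2L_s\varphi(z)R_s+\varphi(z)R_s^2.
\]
By \eqref{eq:LR} and (i), $L_s^2\varphi(z)\approx L_s^2AR_z\approx AR_z\approx\varphi(z)$. Likewise, $\varphi(z)R_s^2\approx\varphi(z)$. This proves (ii).
\end{proof}

For the rest of this subsection $\cM$ and $\cN$ are $\mathrm{II}_1$ factors, and $T\colon L_p(\cM\vt\cR)\to L_p(\cN)$ has norm one. Fix projections $e_1\ge e_2\ge\cdots$ in $\cR$ with $\tau(e_n)=2^{-n}$, and regard $\cR$ as a subalgebra of $\cM\vt\cR$. A \emph{corner of $T$ of level $n$} is an operator of the form
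\[
\varphi\colon L_p(\cM)\to L_p(\cN),\qquad\varphi(z)=2^{n/p}\,T(x(z\otimes e_n)y),
\]
where $x,y\in\cM\vt\cR$ satisfy $x^*x=yy^*=e_n$. Note that $\norm{\varphi}\le1$.

\begin{lemma}\label{lem:exist}
For every $\delta>0$, $T$ has $\delta$-extremal corners of all sufficiently large levels.
\end{lemma}

\begin{proof}
The finite sums $\sum_kc_kv_k$ of multiples of disjoint partial isometries are dense in $L_p$. So, by the $p$-triangle inequality, some partial isometry $v$ has $\norm{Tv}_p^p>(1-\delta)\tau(v^*v)$. Split $v^*v$ into projections of trace $2^{-n}$ and a remainder of smaller trace. If $n$ is large, one of these projections $f$ satisfies $\norm{T(vf)}_p^p\ge(1-\delta)2^{-n}$. Choose $y$ with $y^*y=f$ and $yy^*=e_n$, and put $x=vy^*$.
\end{proof}

We give $\cN\vt B(\ell_2)$ the trace $\tau\otimes\operatorname{Tr}$ and view $\MM_d(\cN)$ as its upper left corner. A \emph{copy} of $\varphi\colon L_p(\cM)\to L_p(\cN)$ is an operator into $L_p(\cN\vt B(\ell_2))$ of the form
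\[
\psi(z)=k^{-1/p}\,U(1_k\otimes\varphi(z))V,
\]
where $U\in\MM_{d,k}(\cN)$ and $V\in\MM_{k,d}(\cN)$ satisfy $U^*U=VV^*=1_k$. Then $\norm{\psi(z)}_p=\norm{\varphi(z)}_p$ for all $z$. The next result says that almost extremal corners are almost unique.

\begin{proposition}\label{prop:unique}
Let $0<\delta<1$. Let $\varphi$ and $\varphi'$ be $\delta$-extremal corners of $T$ of levels $n$ and $n'$, with $m:=2^{n'-n}\ge1/\delta$. For every copy $\psi$ of $\varphi$ there is a copy $\psi'$ of $\varphi'$ with $\rho(\psi,\psi')\le C\delta^{p^3/8}$.
\end{proposition}

\begin{proof}
Let $(x,y)$ and $(x',y')$ define $\varphi$ and $\varphi'$. Put $e=e_{n'}$ and $A'=\varphi'(1)$. All averages are over $k=1,\dots,m$.

\emph{Step 1. Splitting $\varphi$.} Choose $w_k\in\cR$ with $w_k^*w_k=e$ and $\sum_kw_kw_k^*=e_n$. Let $\varphi_k$ be the corner of level $n'$ defined by $x_k=xw_k$ and $y_k=w_k^*y$. Since $w_k$ commutes with $\cM$,
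\[
\varphi=m^{-1/p}\sum_k\varphi_k.
\]
Put $A_k=\varphi_k(1)$ and $\delta_k=1-\norm{A_k}_p^p$. Then $\Ave_k\delta_k\le\delta$. Lemma~\ref{lem:large}, applied to $a_k=m^{-1/p}A_k$, gives $P_k,Q_k\in\cN$ with
\begin{equation}\label{eq:PQ}
\Ave_k\tau(\abs{A_k^*}^p(1-P_k))\le C\delta,\qquad\Ave_k\tau(\abs{A_k}^p(1-Q_k))\le C\delta.
\end{equation}
Each $\varphi_k$ is $(\delta+\delta_k)$-extremal. So Lemma~\ref{lem:approx}(i), inequality \eqref{eq:H} and the concavity of $t^{p/2}$ yield
\begin{equation}\label{eq:step1}
\Ave_k\rho(\varphi_k,P_k\varphi_kQ_k)\le C\delta^{p/2}.
\end{equation}

\emph{Step 2. Comparing the pieces with $\varphi'$.} The projections $f_k=x_kx_k^*$ are mutually orthogonal, and so are the projections $g_k=y_k^*y_k$. Put
\[
\varphi_k'(z)=2^{n'/p}\,T\big((1-f_k)x'(z\otimes e)y'(1-g_k)\big).
\]
By \eqref{eq:spread},
\[
\Ave_k\rho(\varphi_k',\varphi')\le2^{n'}\Ave_k\big(\norm{f_kx'}_p^p+\norm{y'g_k}_p^p\big)\le C\delta^{p/2}.
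\]
The row $X_k=(x_k,(1-f_k)x')$ and the column $Y_k$ with entries $y_k$ and $y'(1-g_k)$ are contractions. Therefore, if $\MM_2(\cM)$ has its normalized trace,
\[
\Psi_k(Z)=2^{(n'-1)/p}\,T(X_k(Z\otimes e)Y_k)
\]
defines a contraction from $L_p(\MM_2(\cM))$ into $L_p(\cN)$, and
\[
\Psi_k(\diag(z,z'))=2^{-1/p}(\varphi_k(z)+\varphi_k'(z')).
\]

Let us see that $\Psi_k$ is almost extremal on average. Put $p_k=1_{(1/2,1]}(P_k)$ and $q_k=1_{(1/2,1]}(Q_k)$. Then $q_k\le2Q_k$ and $1-q_k\le2(1-Q_k)$, and similarly for $p_k$. By \eqref{eq:PQ}, \eqref{eq:H} and \eqref{eq:spread}, the numbers
\[
\beta_k=\norm{A_k-p_kA_kq_k}_p^p+\norm{A'-(1-p_k)A'(1-q_k)}_p^p
\]
have average at most $C\delta^{p/2}$. Since $p_kA_kq_k$ and $(1-p_k)A'(1-q_k)$ are disjoint, $\norm{A_k+A'}_p^p\ge2-\delta_k-\delta-2\beta_k$. Hence $\Psi_k$ is $\varepsilon_k$-extremal, where
\[
\varepsilon_k=\delta_k+\delta+\beta_k+\rho(\varphi_k',\varphi'),\qquad\Ave_k\varepsilon_k\le C\delta^{p/2}.
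\]
Apply Lemma~\ref{lem:approx}(ii) to $\Psi_k$ and the unitary that swaps the two coordinates. We obtain contractions $L_k,R_k\in\cN$ with $\rho(\varphi_k,L_k\varphi_k'R_k)\le C\varepsilon_k^{p/2}$.

The row $U=(P_kL_k)_k$ and the column $V=(R_kQ_k)_k$ are contractions. Put $\chi=m^{-1/p}1_m\otimes\varphi'$. Combining the last estimates with \eqref{eq:step1} gives
\begin{equation}\label{eq:step2}
\rho(\varphi,U\chi V)\le\eta:=C\delta^{p^2/4}.
\end{equation}

\emph{Step 3. Making $U$ and $V$ isometric.} The operator $\chi$ is $\delta$-extremal. Let $B=\chi(1)$ and $D=(1_m-U^*U)^{1/2}$. By \eqref{eq:step2} and \eqref{eq:H},
\[
1-\delta-\eta\le\norm{UB}_p^p\le\tau(\abs{B^*}^pU^*U)^{p/2}.
\]
Thus $\tau(\abs{B^*}^pD^2)\le C\eta$, and \eqref{eq:H} gives $\norm{DB}_p^p\le C\eta^{p/2}$. By Lemma~\ref{lem:approx}(i), $\rho(D\chi,0)\le C\eta^{p/2}$. In the same way, $\rho(\chi D',0)\le C\eta^{p/2}$ for $D'=(1_m-VV^*)^{1/2}$. Hence
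\[
\chi_0=\begin{pmatrix}U\\D\end{pmatrix}\chi\begin{pmatrix}V&D'\end{pmatrix}
\]
is a copy of $\varphi'$ with $\rho(\varphi\oplus0_m,\chi_0)\le C\eta^{p/2}$.

Finally, let $\psi=k^{-1/p}U_0(1_k\otimes\varphi)V_0$ be any copy of $\varphi$. After a permutation of the coordinates, $k^{-1/p}1_k\otimes\chi_0$ is within $C\eta^{p/2}$ of $(k^{-1/p}1_k\otimes\varphi)\oplus0_{km}$. Multiplying it by $U_0\oplus1_{km}$ on the left and by $V_0\oplus1_{km}$ on the right produces $\psi'$.
\end{proof}

\subsection{Operators defined on matrix algebras}
In this subsection $\cM$ is a finite factor, and $\MM_n$ carries its normalized trace. The function $\Phi$ essentially counts the large singular values of an operator. We will show that a single vector in the range of a map, chosen to have as many of them as possible, controls the whole map. Let us call $\ell\in\cM$ an \emph{$\eta$-cutoff} if $0\le\ell\le1$ and $\tau(1-\ell)\le\eta$.

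\begin{lemma}\label{lem:Nikishin}
For every $\eta>0$ there is $K(\eta)$, depending only on $p$ and $\eta$, with the following property. If $H$ is a finite-dimensional Hilbert space and $V\colon H\to\cM$ is linear, there are $\eta$-cutoffs $\ell$ and $r$ such that
\[
\norm{\ell V(x)r}_2\le K(\eta)\norm{V}_{H\to L_p}\norm{x},\quad x\in H.
\]
\end{lemma}

\begin{proof}
Assume that $\norm{V}_{H\to L_p}=1$. Given $\lambda>0$, let $x_0$ maximize $\Phi(Vx)-\lambda\norm{x}^2$, and let $\ell$ and $r$ be associated with $A=Vx_0$ as in Lemma~\ref{lem:Phi}. The maximum is nonnegative, so $\lambda\norm{x_0}^2\le\Phi(A)\le C\norm{x_0}^p$. Thus $\Phi(A)\le\eta$ for some large $\lambda=\lambda(p,\eta)$. By maximality,
\[
\int_\TT\Phi(A+t\zeta Vx)\,d\zeta\le\Phi(A)+\lambda t^2\norm{x}^2.
\]
Lemma~\ref{lem:Phi}(iii) now gives $\norm{\ell V(x)r}_2^2\le\lambda\norm{x}^2$.
\end{proof}

\begin{lemma}\label{lem:UI}
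Let $H$ be a Hilbert space, $S\colon H\to L_p(\cM)$ an operator, and $\delta>0$. There is $\eta>0$ such that $\norm{Sx-\ell(Sx)r}_p^p\le\delta\norm{x}^p$ for all $x\in H$ and all $\eta$-cutoffs $\ell$ and $r$.
\end{lemma}

\begin{proof}
Since $\norm{b-\ell br}_p\le\norm{b-\ell br}_1\le2\eta\norm{b}$ for $b\in\cM$, it suffices to prove that $\tau(\abs{Sx}^p1_{(t,\infty)}(\abs{Sx}))\to0$ as $t\to\infty$, uniformly for $\norm{x}\le1$. By the spectral theorem there is $c_p>0$ such that
\begin{gather*}
\int_0^\infty\Phi(a/s)s^{p-1}\,ds\le C\norm{a}_p^p,\\
\int_{t/2}^\infty\Phi(a/s)s^{p-1}\,ds\ge c_p\,\tau(\abs{a}^p1_{(t,\infty)}(\abs{a})).
\end{gather*}
If the convergence is not uniform, there are $c>0$, unit vectors $x_j$, and disjoint intervals $I_j$ with $\int_{I_j}\Phi(Sx_j/s)s^{p-1}\,ds\ge c$. By Lemma~\ref{lem:Phi}(iv), the mean of $\Phi(\sum_{i\le m}\zeta_iSx_i/s)$ over $\zeta\in\TT^m$ is at least $\Phi(Sx_j/s)$ for each $j\le m$. Therefore
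\[
cm\le C\int_{\TT^m}\Big\lVert S\sum_{i\le m}\zeta_ix_i\Big\rVert_p^p\,d\zeta\le C\norm{S}^pm^{p/2},
\]
which is false for large $m$.
\end{proof}

\begin{proposition}\label{prop:matrix}
For every $\eta>0$ there is $K=K(p,\eta)$ with the following property. Let $T\colon\MM_n\to\cM$ be linear with $\norm{Tz}_p\le\norm{z}_p$ for all $z$. There are $x_0,y_0\in\CC^n$ of norm at most $K$, $(K/n)$-cutoffs $\ell$ and $r$, and a contraction $c\in\cM$ such that the linear map $D\colon\MM_n\to\cM$ given by
\[
D(xy^{t})=\ell\,T(xy_0^{t})\,c\,T(x_0y^{t})\,r+\ell\,T(x_0y^{t})\,c\,T(xy_0^{t})\,r,\quad x,y\in\CC^n,
\]
satisfies $\norm{\ell T(z)r-D(z)}_p\le\eta\norm{z}_2$ for all $z\in\MM_n$.
\end{proposition}

\begin{proof}
Put $B(x,y)=T(xy^t)$, so that $\norm{B(x,y)}_p^p\le\norm{x}^p\norm{y}^p/n$. Fix $0<\lambda<1$. Since $p<1$, the function
\[
\Phi(B(x,y))-\frac{\lambda}{n}(\norm{x}^2+\norm{y}^2)
\]
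attains its maximum at some point $(x_0,y_0)$. Put $A=B(x_0,y_0)$. As the maximum is nonnegative, there is $\kappa\ge1$ such that
\[
\norm{x_0}^2+\norm{y_0}^2\le\kappa\le C\lambda^{-1/(1-p)},\qquad\Phi(A)\le C\kappa^p/n.
\]
Let $\ell$ and $r$ be as in Lemma~\ref{lem:Phi}, and $c=rA^*\ell$. Given $x$ and $y$, put $Y_1=B(x,y_0)$, $Y_2=B(x_0,y)$, $Y_3=B(x,y)$ and $Z_i=\ell Y_ir$. We must estimate
\[
W(x,y):=\ell T(xy^t)r-D(xy^t)=Z_3-Z_1A^*Z_2-Z_2A^*Z_1.
\]

Let $N_\zeta=\left(\begin{smallmatrix}0&\zeta\\1&0\end{smallmatrix}\right)$, and consider in the finite factor $\cM\otimes\MM_2\otimes\MM_2$
\[
F(\zeta,\zeta')=A\otimes1\otimes1+Y_1\otimes N_\zeta\otimes1+Y_2\otimes1\otimes N_{\zeta'}+Y_3\otimes N_\zeta\otimes N_{\zeta'}.
\]
For $\zeta\in\TT$ the matrix $N_\zeta$ is unitary with eigenvalues $\pm\sqrt\zeta$. So, on $\TT^2$, $\Phi(F(\zeta,\zeta'))$ is the average of the four numbers $\Phi(B(x_0\pm\sqrt{\zeta}x,y_0\pm\sqrt{\zeta'}y))$. By maximality, this average is at most $\Phi(A)+\lambda(\norm{x}^2+\norm{y}^2)/n$. Since $F$ is affine in each variable, Lemma~\ref{lem:Phi}(iv) gives the same bound for $\Phi(F(0,0))$.

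We compute $\Phi(F(0,0))$ with Lemma~\ref{lem:Phi}(ii), where now
\[
Z=Z_1\otimes N_0\otimes1+Z_2\otimes1\otimes N_0+Z_3\otimes N_0\otimes N_0.
\]
The matrix $A^*Z$ is strictly triangular and $(A^*Z)^3=0=Z(A^*Z)^2$. Hence $G=1+A^*Z$ has determinant $1$, and $ZG^{-1}=Z-ZA^*Z$. The lower left entry of this $4\times4$ matrix is $W(x,y)$. We conclude that
\[
\Phi(W(x,y))\le4\Phi(ZG^{-1})\le\frac{4\lambda}{n}(\norm{x}^2+\norm{y}^2).
\]

Let $x$ and $y$ be unit vectors and $W=W(x,y)$. Replacing them with $s^{-1/2}x$ and $s^{-1/2}y$ yields
\[
d_s(W)\le\frac{\Phi(W/s)}{\log2}\le\frac{12\lambda}{ns},\quad s>0.
\]
On the other hand, $W=\ell(Y_3-Y_1cY_2-Y_2cY_1)r$ and $\norm{Y_i}_p^p\le\kappa^{p/2}/n$. Hence $d_s(W)\le C\kappa^{p/2}s^{-p}/n$ for $0<s\le1$. Fix $q\in(p,1)$, depending only on $p$, with $(q-p)/(1-q)>p/(1-p)$. Splitting the integral at $\sigma=\lambda^{1/(2-2q)}$ gives
\[
\norm{W}_q^q=q\int_0^\infty s^{q-1}d_s(W)\,ds\le\frac{C}{n}\big(\kappa^{p/2}\sigma^{q-p}+\lambda\sigma^{q-1}\big).
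\]
By the choice of $q$, both terms in parentheses tend to $0$ with $\lambda$. So $\norm{W}_q^q\le\eta^q/n$ for some $\lambda=\lambda(p,\eta)$, and this choice determines $K$. The singular value decomposition of $z$ and the $q$-triangle inequality now give $\norm{\ell T(z)r-D(z)}_q\le\eta\norm{z}_q$. As $p<q<2$, we are done.
\end{proof}

\section{Applications to the isomorphic classification of the spaces $L_p(\cM)$}\label{sect:main}\noindent
We begin with the embedding problem.

\begin{theorem}\label{thm:McDuff}
Let $0<p<1$, and let $\cM$ and $\cN$ be $\mathrm{II}_1$ factors with $\cM$ McDuff. The following are equivalent.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item There is a nonzero operator from $L_p(\cM)$ into $L_p(\cN)$.
\item $L_p(\cM)$ is isomorphic to a subspace of $L_p(\cN)$.
\item $L_p(\cM)$ is isometric to a subspace of $L_p(\cN)$.
\item $\cM$ or $\cM^{\op}$ is isomorphic to a subfactor of $\cN$.
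\end{enumerate}
\end{theorem}

\begin{proof}
Since $L_p(\cM)$ and $L_p(\cM^{\op})$ are isometric, (iv) implies (iii). The implications from (iii) to (ii) and from (ii) to (i) are obvious.

Assume (i). Then there is a norm-one operator $T\colon L_p(\cM\vt\cR)\to L_p(\cN)$. By Lemma~\ref{lem:exist}, it has $2^{-j}$-extremal corners $\varphi_j$, $j\ge1$, of levels $n_j$ with $n_{j+1}\ge n_j+j$. Proposition~\ref{prop:unique} yields, recursively, copies $\psi_j$ of $\varphi_j$ such that
\[
\rho(\psi_j,\psi_{j+1})\le C2^{-jp^3/8}.
\]
Hence $(\psi_j(z))_j$ converges in $L_p(\cN\vt B(\ell_2))$ for every $z\in\cM$. The limit $\psi$ satisfies $\norm{\psi(z)}_p\le\norm{z}_p$ and $\norm{\psi(1)}_p=1$, so it extends to a $0$-extremal operator. By Lemma~\ref{lem:exact}, $\cM$ or $\cM^{\op}$ is isomorphic to a subfactor of some $\cN^t$. Amplifying by $1/t$ and using $\cM^{1/t}\cong\cM$ gives (iv).
\end{proof}

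\begin{corollary}\label{cor:continuum}
Let $0<p<1$, and let $(\cM_\alpha)_{\alpha\in\TT}$ be as in Theorem~\ref{thm:NPS}. Given a $\mathrm{II}_1$ factor $\cN$, every operator from $L_p(\cM_\alpha\vt\cR)$ into $L_p(\cN)$ is zero for all but countably many $\alpha$. Consequently, the spaces $L_p(\cM_\alpha\vt\cR)$ fall into a continuum of isomorphism types, and no $L_p(\cN)$ contains isomorphic copies of all of them.
\end{corollary}

\begin{proof}
If there is a nonzero operator then, by Theorem~\ref{thm:McDuff}, $\cM_\alpha$ embeds into $\cN$ or $\cN^{\op}$, hence into $\cN\vt\cN^{\op}$. By Theorem~\ref{thm:NPS}, this happens for at most countably many $\alpha$. Taking $\cN=\cM_\beta\vt\cR$ shows that each isomorphism type occurs for at most countably many indices.
\end{proof}

Next we answer (Q1). Here no assumption is made on $\cM$.

\begin{theorem}\label{thm:hyperfinite}
Let $0<p<1$ and let $\cM$ be a $\mathrm{II}_1$ factor. If $L_p(\cM)$ is isomorphic to a complemented subspace of $L_p(\cR)$, then $\cM\cong\cR$.
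\end{theorem}

\begin{proof}
Let $S\colon L_p(\cM)\to L_p(\cR)$ and $T\colon L_p(\cR)\to L_p(\cM)$ be operators with $TS=\mathrm{Id}$ and $\norm{T}<1$. We first fix the constants, none of which will depend on the unitaries chosen below.

Let $\eta=1/16$, and let $K_1=K(\eta)$ be as in Lemma~\ref{lem:Nikishin}. Pick $\delta>0$ with $K_1(3\delta)^{1/p}\le\eta$. Let $\eta_0$ be provided by Lemma~\ref{lem:UI} for $\delta$ and the restriction of $S$ to $L_2(\cM)$, and put $K_2=(1+\norm{S})K(\eta_0)$. Let $K_3$ be the constant of Proposition~\ref{prop:matrix} for the accuracy $\delta^{1/p}/K_2$. Finally, put $K_4=K_1K_3$ and $t=2K_2^2K_4^2/\eta$.

Suppose that $\cM$ is not hyperfinite. Let $u_1,\dots,u_k$ be given by Theorem~\ref{thm:Connes} for $\theta=1/(8K_4^2t)$, and let $H$ be their span in $L_2(\cM)$.

\emph{Step 1. Reduction to matrices.} The space $H$ is finite-dimensional, and an increasing union of matrix subalgebras is dense in $L_p(\cR)$. So $S|_H$ can be approximated as closely as we wish by a map $S_0\colon H\to\MM_n\subseteq\cR$, with $n\ge K_3/\eta$. Lemma~\ref{lem:Nikishin} gives $\eta_0$-cutoffs $\ell_0,r_0\in\MM_n$ such that $S_1=\ell_0S_0r_0$ satisfies $\norm{S_1u}_2\le K_2\norm{u}_2$. Likewise, approximate $T|_{\MM_n}$ by a map $T_0\colon\MM_n\to\cM$ with $\norm{T_0z}_p\le\norm{z}_p$. If both approximations are close enough, the choice of $\eta_0$ ensures that
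\begin{equation}\label{eq:TS}
\norm{u-T_0S_1u}_p^p\le2\delta\norm{u}_2^p,\quad u\in H.
\end{equation}

\emph{Step 2. Factorization.} By Lemma~\ref{lem:Nikishin}, there are $\eta$-cutoffs $\ell_1,r_1\in\cM$ such that $T_1=\ell_1T_0r_1$ satisfies $\norm{T_1z}_2\le K_1\norm{z}_2$. Proposition~\ref{prop:matrix}, applied to $T_1$, gives $\eta$-cutoffs $\ell_2$ and $r_2$ and a map $D$ with
\begin{equation}\label{eq:TD}
\norm{\ell_2T_1(S_1u)r_2-D(S_1u)}_p^p\le\delta\norm{u}_2^p,\quad u\in H.
\end{equation}
Moreover, $D(xy^t)=a(x)b(y)+a'(y)b'(x)$, where $a$, $b$, $a'$ and $b'$ are linear maps from $\CC^n$ into $L_2(\cM)$ of norm at most $K_4n^{-1/2}$. By the singular value decomposition,
\begin{equation}\label{eq:DL1}
\norm{D(z)}_1\le2K_4^2\norm{z}_1,\quad z\in\MM_n.
\end{equation}

By \eqref{eq:TS} and \eqref{eq:TD}, the map $E(u)=\ell_2\ell_1ur_1r_2-D(S_1u)$ from $H$ into $\cM$ has norm at most $(3\delta)^{1/p}$ as an operator into $L_p(\cM)$. A last application of Lemma~\ref{lem:Nikishin} gives $\eta$-cutoffs $\ell_3$ and $r_3$ with $\norm{\ell_3E(u)r_3}_2\le\eta\norm{u}_2$. Since $\norm{1-\ell_3\ell_2\ell_1}_1\le3\eta$ and $\norm{1-r_1r_2r_3}_1\le3\eta$, we obtain
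\[
\abs{1-\tau(u_\nu^*\ell_3D(S_1u_\nu)r_3)}\le7\eta,\quad\nu=1,\dots,k.
\]
Discarding the singular values of $S_1u_\nu$ that exceed $t$, we get $z_\nu\in\MM_n$ with $\norm{z_\nu}\le t$ and $\norm{S_1u_\nu-z_\nu}_1\le K_2^2/t$. By \eqref{eq:DL1} and the choice of $t$,
\begin{equation}\label{eq:lower}
\Big\lvert\sum_\nu\tau(u_\nu^*\ell_3D(z_\nu)r_3)\Big\rvert\ge(1-8\eta)k=\frac k2.
\end{equation}

\emph{Step 3. The contradiction.} Let $a_i$, $b_i$, $a_i'$ and $b_i'$ be the values of $a$, $b$, $a'$ and $b'$ at the $i$th unit vector. The sum of the squares of the $L_2$-norms of each of these four families is at most $K_4^2$. Put $X_{ij}=\sum_\nu(z_\nu)_{ij}u_\nu^*$. The sum in \eqref{eq:lower} equals
\[
\sum_{i,j}\tau(b_jr_3X_{ij}\ell_3a_i)+\sum_{i,j}\tau(b_i'r_3X_{ij}\ell_3a_j').
\]
The matrix $(X_{ij})$ and its transpose are the adjoints of $\sum_\nu z_\nu^*\otimes u_\nu$ and $\sum_\nu\overline{z_\nu}\otimes u_\nu$, respectively. So both have norm at most $\theta kt$. By the Cauchy--Schwarz inequality, the left-hand side of \eqref{eq:lower} is at most $2K_4^2\theta kt=k/4$. This contradiction shows that $\cM$ is hyperfinite.
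\end{proof}

\section{Further applications}\label{sect:further}\noindent
For $2\le n<\infty$ and $0<p<1$, the spaces
\[
L_p(\cR),\qquad L_p(L(\FF_n)),\qquad L_p(L(\FF_n)\vt\cR)
\]
are pairwise non-isomorphic. Theorem~\ref{thm:hyperfinite} separates the first one from the other two. By Ozawa's theorem \cite{Ozawa}, the relative commutant of a diffuse subalgebra of $L(\FF_n)$ is injective. Hence neither $L(\FF_n)\vt\cR$ nor its opposite is a subfactor of $L(\FF_n)$. By Theorem~\ref{thm:McDuff}, every operator from the third space into the second one is zero.

Theorem~\ref{thm:McDuff} also gives an invariant for arbitrary $\mathrm{II}_1$ factors. Let $T\colon L_p(\cM)\to L_p(\cN)$ be nonzero, and pick a unitary $u\in\cM$ with $T(u)\neq0$. The map $z\mapsto T(uz)$ is nonzero on $L_p(\cP)$ for every subfactor $\cP$ of $\cM$. Therefore every McDuff subfactor of $\cM$ is isomorphic or anti-isomorphic to a subfactor of $\cN$. In particular, factors with isomorphic $L_p$-spaces have the same McDuff subfactors up to isomorphism and anti-isomorphism.

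The McDuff property enters our argument in Proposition~\ref{prop:unique}, where it lets us subdivide a corner of $T$ without changing its domain. We do not know whether, for a general $\mathrm{II}_1$ factor $\cM$, a nonzero operator from $L_p(\cM)$ into $L_p(\cN)$ forces $\cM$ or $\cM^{\op}$ to embed into an amplification of $\cN$.

\end{document}
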